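\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm, times}
\usepackage[T1]{fontenc}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\P{\mathbf{P}}
\def\E{\mathbf{E}}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cL{\mathcal{L}}
\def\eps{\varepsilon}
\def\tr{\operatorname{tr}}
\def\LK{L\'evy--Khintchine}

\begin{document}

\title{\LK\ random matrices without self-adjointness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a limiting eigenvalue distribution exists for non-Hermitian \LK\ random matrices. These have i.i.d.\ entries, whose law may depend on the dimension, and row sums that converge in distribution. Our only further hypothesis is a logarithmic moment of order $1+\beta$. The entries may be dense, sparse, heavy-tailed, or any mixture of these, and they need not have a density.

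The result persists when an independent Hermitian \LK\ matrix is added. More generally, nondegenerate i.i.d.\ noise, even with boundedly many nonzero entries per row on average, regularizes an arbitrary matrix with the same logarithmic moment: the eigenvalue distribution of the sum converges as soon as its shifted singular value distributions do.
\end{abstract}

\tableofcontents

\section{Introduction}

Jung \cite{Jun} showed that Wigner matrices, sparse matrices and heavy-tailed matrices obey a single theorem. If the entries of a Hermitian matrix are i.i.d.\ up to symmetry and the row sums converge in law, then a limiting spectral distribution (LSD) exists. When the symmetry is dropped, his result describes the singular values. The present paper treats the eigenvalues, for which each of the three families has so far had a separate theory.

For entries with a fixed law of finite variance, the LSD is the circular law. This was proved in full by Tao and Vu \cite{TV}, who also allowed a deterministic matrix to be added. Han and Song \cite{HS} recently treated very general variance profiles, under a regularity condition on the entries which excludes atoms.

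For sparse matrices, the circular law persists as long as the expected number of nonzero entries in a row diverges; see Wood \cite{Woo}, Rudelson and Tikhomirov \cite{RT}, and \cite{SSS2}. The closest result to ours is that of Sah, Sahasrabudhe and Sawhney \cite{SSS}, who proved that an LSD exists for Bernoulli$(d/n)$ entries with $d$ fixed. They remark that their proof adapts to light-tailed weights. He and Huang \cite{HH} have since settled the corresponding problem for random $d$-regular digraphs.

For entries in the domain of attraction of a stable law, Bordenave, Caputo and Chafa\"i \cite{BCC} obtained an LSD under a bounded density assumption. Related results are due to Campbell and O'Rourke \cite{CO} for correlated pairs of entries, and to Heiny and Louvaris \cite{HL} for self-normalized rows.

In all three families the difficulty is to control the small singular values of the shifted matrix; see the survey \cite{BC}. We give one argument for all of them, and for every triangular array in between.

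Let $\xi_n$ be complex random variables such that the sum of $n$ independent copies of $\xi_n$ converges in law. The limit is infinitely divisible on $\C=\R^2$. Let $\sigma^2$ be the trace of its Gaussian covariance, and let $\Pi$ be the image of its L\'evy measure under $x\mapsto|x|$. A {\bf non-Hermitian \LK\ ensemble} with characteristics $(\sigma^2,\Pi)$ is a sequence of $n\times n$ matrices with zero diagonal whose other entries are independent copies of $\xi_n$. A {\bf Hermitian} one is a sequence of Hermitian matrices with zero diagonal and independent copies of $\xi_n$ above it. (Unlike \cite{Jun}, we ask that the entries, and not only their moduli, be identically distributed.) An ensemble is {\bf nondegenerate} if $(\sigma^2,\Pi)\ne(0,0)$. We shall assume that, for some $\beta\in(0,1]$,
\begin{equation}\label{LM}
\sup_n\ n\,\E\big[(\log|\xi_n|)^{1+\beta}1_{\{|\xi_n|>1\}}\big]<\infty .
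\end{equation}
This holds in each of the three families above.

\subsection{Main results}

The empirical spectral distribution (ESD) of an $n\times n$ matrix $Y$ gives mass $1/n$ to each eigenvalue. We write $s_1(Y)\ge s_2(Y)\ge\cdots$ for the singular values and $\nu_Y$ for their empirical distribution.

\begin{thm}[Existence of the LSD]\label{thm:main}
Let $(\cC_n)$ and $(\cA_n)$ be independent Hermitian and non-Hermitian \LK\ ensembles satisfying \eqref{LM}. Suppose that $(\cA_n)$ is nondegenerate or identically zero. Then the ESD of $\cC_n+\cA_n$ converges weakly, in probability, to a nonrandom probability measure $\mu$ on $\C$ which depends only on the two pairs of characteristics. Moreover, for each $z\in\C$ the measures $\nu_{\cC_n+\cA_n-z}$ converge in probability to a nonrandom limit $\nu_z$, and
\begin{equation}\label{brown}
\mu=\frac1{2\pi}\Delta U,\qquad U(z):=\int\log x\ \nu_z(dx).
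\end{equation}
\end{thm}

Formula \eqref{brown} says that $\mu$ is the Brown measure of the limit. The case $\cA_n=0$ is the setting of \cite[Theorem 1.1]{Jun}. At the other extreme we obtain the following.

\begin{cor}[I.i.d.\ entries]\label{cor:iid}
Every non-Hermitian \LK\ ensemble satisfying \eqref{LM} has an LSD, which depends only on $(\sigma^2,\Pi)$. If $\Pi=0$, it is the uniform law on the disc of radius $\sigma$.
\end{cor}

The Hermitian summand plays no special role in the proof. Put
$$H(A):=\frac1n\sum_{k=1}^n\log^{1+\beta}(e+s_k(A)).$$

\begin{thm}[Arbitrary deformations]\label{thm:def}
Let $X_n$ have zero diagonal and i.i.d.\ off-diagonal entries distributed as $\xi_n$, whose sums need not converge. Let $B_n$ be any matrix independent of $X_n$, and put $Y_n=B_n+X_n$. With $\xi_n'$ an independent copy of $\xi_n$, assume that
\begin{gather}
\sup_n\Big(\E H(B_n)+n\,\E\big[|\xi_n|^21_{\{|\xi_n|\le1\}}+\log^{1+\beta}(e+|\xi_n|)1_{\{|\xi_n|>1\}}\big]\Big)<\infty,\label{H1}\\
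\liminf_{n\to\infty}\ n\,\E\min(1,|\xi_n-\xi_n'|^2)>0.\label{H2}
\end{gather}
Then for every $R\ge1$,
\begin{equation}\label{UI}
\lim_{\eta\searrow0}\ \limsup_{n\to\infty}\int_{|z|\le R}\E\,\frac1n\sum_{k=1}^n\log\Big(1+\frac{\eta^2}{s_k(Y_n-z)^2}\Big)\,dz=0 .
\end{equation}
Consequently, if $\nu_{Y_n-z}$ converges in probability to a nonrandom $\nu_z$ for almost every $z$, then the ESD of $Y_n$ converges in probability to the probability measure \eqref{brown}.
\end{thm}

\noindent{\bf Remarks:}
\begin{enumerate}
\item Corollary \ref{cor:iid} covers Bernoulli$(d/n)$ entries with arbitrary complex weights having a logarithmic moment of order $1+\beta$, and heavy-tailed entries without a density. It also gives the circular law for every centered i.i.d.\ triangular array satisfying Lindeberg's condition. An i.i.d.\ diagonal can be absorbed into $B_n$.
\item \'Sniady \cite{Sni} showed that Gaussian noise makes the ESD of a non-normal matrix follow its Brown measure. By Theorem \ref{thm:def}, Bernoulli$(d/n)$ noise does so too, for any $d>0$, with the Brown measure now that of the sum. Without \eqref{H2} the statement fails, as $X_n=0$ and a nilpotent Jordan block $B_n$ show.
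\item The statement one would like best allows an arbitrary joint law for each pair of mirrored entries. We have not proved it. Our argument changes one entry while leaving its mirror image fixed, so it does not reach, for instance, sparse complex symmetric matrices. Also, our convergence is in probability, as in \cite{SSS}, whereas that of \cite{Jun} and \cite{BCC} is almost sure. We do not know whether \eqref{LM} can be dropped; a logarithmic moment of order one is the usual condition for a Brown measure to be defined.
\end{enumerate}

The proof of \eqref{UI} follows the log-determinant, regularized at level $e^{-T}$, as $T$ grows from a constant to $\infty$. Section \ref{sec:det} sets this up. Section \ref{sec:spread} contains the main new tool, a deterministic lemma saying that for most $z$, approximate null vectors of $A-z$ are spread over many coordinates. It takes the place of graph expansion and $\eps$-nets. Section \ref{sec:one} shows that little is lost between $T$ and $1.1T$, and Section \ref{sec:many} passes through unboundedly many such scales at once. Section \ref{sec:proofs} proves the main results, and the appendix states the known results that we quote.

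Some ideas are borrowed. Saving rows of high degree for last is an idea of \cite{SSS}. Rank-one changes of a regularized determinant are also used in \cite{HH}. The deletion of a few random rows in Section \ref{sec:many} is a version of the pinning technique, as used for ranks in \cite{CEGHR}. Lemma \ref{lem:small} is a variant of the row-to-subspace estimate in \cite{TV}.

\section{Regularized determinants}\label{sec:det}

Until the proof of Theorem \ref{thm:def} is complete, we assume its hypotheses, take $n$ large, and drop $n$ from the notation. We fix $R\ge1$ and let $z$ be {\it uniformly distributed} on $\{|z|\le R\}$, independently of everything else. Thus $\P$ and $\E$ include the average over $z$. The constants $C,c>0$ depend only on $R$, $\beta$ and the bounds in \eqref{H1} and \eqref{H2}. We put
$$b:=\beta/(1+\beta),\qquad a:=10/b .$$

\subsection{A path of ensembles}

Choose $\kappa\in(0,1/4]$ with $n\E\min(1,|\xi-\xi'|^2)\ge4\kappa$. Let $h=h_n$ be the largest number in $(0,1]$ such that $n\P(|\xi-\xi'|\ge h)\ge2\kappa$. If $h<1$, then $n\P(|\xi-\xi'|>h)\le2\kappa$, and so
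\begin{equation}\label{var}
n\,\E\big[|\xi-\xi'|^21_{\{|\xi-\xi'|\le h\}}\big]\ge2\kappa .
\end{equation}
In either case $h\ge cn^{-1/2}$.

Let $\cL$ be the law of $\xi$, and let $\omega$ be its conditional law given $|\xi-\xi'|\ge h$. Then $\cL\ge(2\kappa/n)\omega$. By the symmetry between $\xi$ and $\xi'$, one can sample from $\omega$ by drawing a pair of points at distance at least $h$ and choosing one of them with a fair coin. For $s\in[0,1]$, define the probability measure
$$\cL_s:=\omega+e^{\kappa(1-s)/n}(\cL-\omega).$$
Then $\cL_1=\cL$ and
\begin{equation}\label{laws}
(\kappa/n)\,\omega\le\cL/2\le\cL_s\le2\cL .
\end{equation}
Start from a matrix with zero diagonal and i.i.d.\ entries of law $\cL_0$. Overwrite each off-diagonal entry, at rate $\kappa/n$, by fresh samples from $\omega$. The matrix $X_s$ obtained at time $s$ has i.i.d.\ entries of law $\cL_s$. We set $M_s:=B+X_s-z$.

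We call $A=B+\tilde X$ {\bf admissible} if $\tilde X$ is independent of $B$ and has independent rows, each with a law at most twice that of the corresponding row of some $X_s$.

\subsection{Basic estimates}

For a rectangular matrix $N$ and $T\ge0$, put $\eta=e^{-T}$ and
\begin{gather*}
f_T(N):=\tfrac12\log\det(NN^*+\eta^2),\\
P_T(N):=\eta^2(NN^*+\eta^2)^{-1},\qquad Q_T(N):=\eta^2(N^*N+\eta^2)^{-1}.
\end{gather*}
For square $N$ we set $f_\infty(N)=\log|\det N|$. We write $N^I$ for $N$ with the rows in $I$ deleted, and
$$\Phi_T(s):=\frac1n\E f_T(M_s).$$
This is nonincreasing in $T$. The claim \eqref{UI} is that $\lim_{T\to\infty}\limsup_n(\Phi_T(1)-\Phi_\infty(1))=0$.

\begin{lem}[A priori bounds]\label{lem:apriori}
Let $A$ be admissible and $M=A-z$. Put
$$\Sigma_m:=\sum_{k\le m}\log(1+s_k(M)),\qquad \Gamma:=\frac1n\big(\Sigma_n+\log^-|\det M|\big).$$
Then $\E H(A)\le C$, $\ \Sigma_m\le Cn(m/n)^bH(A)^{1-b}$ and $\E\Gamma^{1+\beta}\le C$. For every set $I$ of $m$ rows,
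\begin{equation}\label{interlace}
-mT\le f_T(M)-f_T(M^I)\le\Sigma_m,\qquad |f_T(M^I)|\le n\Gamma .
\end{equation}
Finally, if $K\ge1$ and $T\ge Kn$, then
\begin{equation}\label{tail}
\Phi_T(s)-\Phi_\infty(s)\le CK^{-\beta}+e^{-n}.
\end{equation}
\end{lem}

\begin{proof}
The function $\phi(x)=\log^{1+\beta}(e+x)$ is concave and subadditive on $[0,\infty)$. Hence $nH(\tilde X)\le C\tr\phi(\tilde X\tilde X^*)\le C\sum_i\phi(\|\tilde X_{i\cdot}\|^2)$. Each term has bounded expectation by \eqref{H1}: use Jensen's inequality for the entries of modulus at most $1$ and subadditivity for the others. Since $s_{2k-1}(A)\le s_k(B)+s_k(\tilde X)$, we get $\E H(A)\le C$.

The bound on $\Sigma_m$ is H\"older's inequality. Next, $\log^-|\det M|$ is at most the sum of $\log^-|z-\lambda|$ over the eigenvalues $\lambda$ of $A$, and $\E(\log^-|z-\lambda|)^2\le C$ for each fixed $\lambda$. This bounds $\E\Gamma^{1+\beta}$. The inequalities \eqref{interlace} follow from $s_k(M)\ge s_k(M^I)\ge s_{k+m}(M)$ and $f_T(M)\ge\log|\det M|$.

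On $\{\Gamma\le K/2\}$ we have $s_n(M)\ge e^{-n\Gamma}\ge e^{-T/2}$, so $f_T(M)-f_\infty(M)\le ne^{-T}$. Elsewhere this difference is at most $2n\Gamma$. This gives \eqref{tail}.
\end{proof}

From now on we write
$$T':=1.1\,T .$$
Let $D_T(M^I)$ be the number of the $n-|I|$ singular values of $M^I$ that are at most $e^{-0.9T}$. Deleting a further row lowers $D_T$ by $0$ or $1$. A singular value contributes at most $T$ to $f_T-f_{T'}$, and at most $e^{-T/5}$ if it exceeds $e^{-0.9T}$. By \eqref{interlace} and H\"older's inequality, for any random set $I$ and any $x>0$,
\begin{equation}\label{count}
\frac1n\E\big[f_T(M^I)-f_{T'}(M^I)\big]\le x+e^{-T/5}+C\,\P\big(D_T(M^I)\ge xn/T\big)^b .
\end{equation}

\begin{lem}[Changing a row or an entry]\label{lem:rankone}
Let $r$ be row $i$ of $N$. Write $P=P_T(N)$, $Q=Q_T(N)$ and $Q'=Q_T(N^{\{i\}})$. Then $Q'\ge Q$ and
\begin{equation}\label{row}
f_T(N)-f_T(N^{\{i\}})=\tfrac12\log(\eta^2+rQ'r^*)=-\tfrac12\log(P_{ii}/\eta^2).
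\end{equation}
Moreover, for every column $j$ and every $d\in\C$,
\begin{equation}\label{entry}
f_T(N+d\,e_ie_j^\top)-f_T(N)\ge\frac12\log^+\frac{|d|^2P_{ii}Q_{jj}}{\eta^2}-\frac12\log\frac{Q'_{jj}}{Q_{jj}} .
\end{equation}
\end{lem}

\begin{proof}
Equation \eqref{row} is the Schur complement formula. Put $Z=\eta^2+rQ'r^*$. The Sherman--Morrison formula gives $Q'=Q+Q'r^*rQ'/Z$. Let $w=(Q'r^*)_j/Z$ and $u=Q_{jj}/Z=P_{ii}Q_{jj}/\eta^2$, so that $Q'_{jj}/Q_{jj}=1+|w|^2/u$. By \eqref{row}, the left side of \eqref{entry} equals $\frac12\log G$, where $G=|1+dw|^2+|d|^2u$. Clearly $G\ge|d|^2u$. Cauchy--Schwarz applied to $1=(1+dw)-dw$ gives $G\,(1+|w|^2/u)\ge1$. The two bounds together prove \eqref{entry}.
\end{proof}

\section{Spreading of approximate null vectors}\label{sec:spread}

In the following lemma the matrix is deterministic and only $z$ is random. The idea is that a vector concentrated on a small set $W$ of coordinates makes the $W\times W$ block of $A-z$ nearly singular, which for fixed $W$ is rare in $z$. Subharmonicity lets us keep $W$ fixed while $z$ varies in a small square.

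\begin{lem}[Spreading]\label{lem:spread}
Let $0<\eps\le\eps_0(R,\beta)$, $\theta=\eps^a$, $t\ge\eps^{-a}$ and $\eta>0$. Let $A$ be an $n\times n$ matrix with $H(A)\le1/\eps$. Let $N=N(z)$ be obtained from $A-z$ by deleting a fixed set of rows and a fixed set $J$ of columns, and put $Q=\eta^2(N^*N+\eta^2)^{-1}$. Let $E$ be the set of $z$ with $|z|\le R$ for which both of the following hold.
\begin{itemize}
\item[(i)] There is a space $V$ of vectors vanishing on $J$, with $\dim V\ge\eps n/t$, such that $\|Nv\|\le\eta\|v\|$ and $\|(A-z)v\|\le e^{-t}\|v\|$ for all $v\in V$.
\item[(ii)] Fewer than $\theta n$ indices $j\notin J$ satisfy $Q_{jj}\ge e^{-t}$.
\end{itemize}
Then $\P(z\in E)\le\eps$.
\end{lem}

\begin{proof}
Put $r=\lceil\eps n/t\rceil$, $u=\eps^2t$ and $\rho=\eps^3$, so that $ru\ge\eps^3n$. The number of singular values of $A$ above $e^u$ is at most $nH(A)/u^{1+\beta}\le r/4$. Replacing them by zero, we write $A=A'+A''$ with $\|A'\|\le e^u$, $\ s_k(A')\le s_k(A)$ and $\operatorname{rank}A''\le r/4$.

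{\it Step 1: two small exceptional sets.} By Cauchy--Binet, $\det(N^*N+\eta^2)$ is a sum of squared moduli of polynomials in $z$ of degree at most $n$. So $F(z):=\log\det(N^*N+\eta^2)$ is subharmonic, with Riesz mass at most $2n$. Let $\chi(z)\ge0$ be the average of $F$ over the disc of radius $2\rho$ about $z$, minus $F(z)$. By \eqref{jensen}, $\int\chi\le2\pi\rho^2n$. Hence $\{\chi>ru/2\}$ has area at most $C\eps^3$.

Tile the plane by squares of side $\rho$. Call a square $\Omega$ crowded if $E\cap\Omega$ has area at least $\eps\rho^2/4$. The other squares contribute at most $\eps/2$ to $\P(z\in E)$. For a crowded square, let $W$ be the set of $j\notin J$ such that $Q_{jj}\ge e^{-t}$ on at least half of $E\cap\Omega$. By (ii), $|W|\le2\theta n$. Put
$$g(z):=\sum_k\log^-s_k(A'_{WW}-z)=\sum_k\log^+s_k(A'_{WW}-z)-\log|\det(A'_{WW}-z)|.$$
The last sum is at most $C\theta^bn/\eps$, by H\"older's inequality. The determinant is, up to sign, a monic polynomial of degree $|W|$. So the average of $g$ over $\Omega$ is at most
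$$C\theta^bn/\eps+|W|\big(C+\log(1/\rho)\big)\le\eps^6n .$$
Hence $\{g>ru/4\}$ occupies a fraction at most $4\eps^3$ of $\Omega$.

It now suffices to show that no $z_0\in E\cap\Omega$, with $\Omega$ crowded, has both $\chi(z_0)\le ru/2$ and $g(z_0)\le ru/4$. Indeed, this gives $\P(z\in E)\le\eps/2+C\eps^3\le\eps$. Suppose that there is such a $z_0$.

{\it Step 2: a large minor of $Q(z_0)$ outside $W$.} At most $r/4$ singular values of $A'_{WW}-z_0$ are below $e^{-u}$. So $V$ has a subspace $V'$ of dimension $r'=\lceil r/2\rceil$ on which $A''v=0$ and $\|(A'_{WW}-z_0)v_W\|\ge e^{-u}\|v_W\|$. Restricting $(A-z_0)v$ to $W$, we find for $v\in V'$ that
$$e^{-u}\|v_W\|\le e^{-t}\|v\|+e^u\|v_{W^c}\|,\qquad\text{whence}\qquad\|v_{W^c}\|\ge e^{-3u}\|v\| .$$
Let $O$ be a matrix whose columns are an orthonormal basis of $V'$, and write $O_S$ for its rows indexed by $S$. By Cauchy--Binet, the sum of $|\det O_S|^2$ over all $S\subset(W\cup J)^c$ of size $r'$ is at least $e^{-6ur'}$. The number of terms is at most $(en/r')^{r'}\le(2et/\eps)^{r'}\le(e^u/2)^{r'}$.

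The bound $\|Nv\|\le\eta\|v\|$ says that $O^*Q^{-1}O\le2$. Therefore $Q\ge O(O^*Q^{-1}O)^{-1}O^*\ge\frac12OO^*$. We conclude that for some $S\subset(W\cup J)^c$ with $|S|=r'$,
$$\psi(z):=-\log\det Q_{SS}(z)\qquad\text{satisfies}\qquad\psi(z_0)\le7ur'.$$

{\it Step 3: the minor stays large near $z_0$.} Let $F_S$ be defined like $F$, with the columns in $S$ also deleted. By Jacobi's identity for minors of an inverse, $\psi=F-F_S+\text{const}$. Since $F_S$ is subharmonic, the average of $\psi$ over the disc of radius $2\rho$ about $z_0$ is at most $\psi(z_0)+\chi(z_0)\le8ur'$.

By Hadamard's inequality, $\psi\ge\sum_{j\in S}\log(1/Q_{jj})$, and each term is nonnegative. The disc contains $\Omega$ and has area $4\pi\rho^2$. As $j\notin W$, each term exceeds $t$ on a subset of $\Omega$ of area at least $\eps\rho^2/8$. So the average of $\psi$ is at least $r'\eps t/(32\pi)$. For small $\eps$ this exceeds $8ur'=8\eps^2tr'$, a contradiction.
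\end{proof}

\begin{cor}[Spreading on both sides]\label{cor:spread}
Let $A$ be admissible, $M=A-z$, and let $I$ be a random set of rows, with $(A,I)$ independent of $z$. Let $\eps\le\eps_0$, $\theta=\eps^a$ and $T\ge10\eps^{-a}$. Outside an event of probability $C\eps$, the inequality $D_T(M^I)\ge10\eps n/T$ implies that
$$\#\{i\notin I:P_{T'}(M^I)_{ii}\ge e^{-T/2}\}\ge\theta n,\qquad\#\{j:Q_{T'}(M^I)_{jj}\ge e^{-T/2}\}\ge\theta n .$$
\end{cor}

\begin{proof}
We have $H(A)\le1/\eps$ outside an event of probability $C\eps$. Apply Lemma \ref{lem:spread} twice, with $t=T/10$ and $\eta=e^{-0.9T}$. For the second bound take $N=M^I$, and let $V$ be spanned by the right singular vectors of $M$ with singular value at most $\eta$. Its dimension is $D_T(M)\ge D_T(M^I)$. For the first bound use $A^\top$, $J=I$ and $N=(M^I)^\top$, with $V$ defined in the same way from $N$. Note that $Q_T(N)$ and $P_T(M^I)$ have the same diagonal. Finally, $P_{T'}\ge e^{-0.4T}P_{0.9T}$, and likewise for $Q$.
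\end{proof}

\section{A single scale}\label{sec:one}

\begin{prop}[No loss on one scale]\label{prop:one}
For every $\gamma>0$ there is $T_*$ such that, whenever $n\ge T_*$, $s\in[0,1]$ and $T\ge T_*(1+\log(1/h))$,
$$\Phi_T(s)-\Phi_{T'}(s)\le\gamma .$$
\end{prop}

The proof deletes a large multiple of $n/T$ rows that carry unusually much noise. Deleting them removes the small singular values, and restoring them costs little.

\begin{proof}
By \eqref{tail} there is $K\ge1$ such that the claim holds for $T\ge Kn$. So let $T\le Kn$. Fix a small $\eps$ and put
$$\theta=\eps^a,\qquad\Lambda=K\eps^{-a-1},\qquad\delta=\eps/\Lambda,\qquad L=\lceil\delta^{-3a-2}\rceil,\qquad\tau=\Lambda/T .$$
We take $T_*$ large in terms of $K$ and $\eps$. The constants $C$ depend on neither.

By \eqref{laws}, we may generate $X_s$ by marking each off-diagonal position independently with probability $\kappa/n$, and drawing the marked entries from $\omega$ and the others from a suitable law. A {\it heavy} row is a row conditioned to have exactly $L$ marks. This event has probability at least $\frac12e^{-\kappa}\kappa^L/L!\ge\tau$. Hence the law of each row is a mixture of the heavy law, with weight $\tau$, and of a second law. Let $X^\circ$ have independent rows drawn from the second law. Then $B+X^\circ$ is admissible, and we put $M^\circ=B+X^\circ-z$.

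Give the rows independent labels, uniform on $[0,1]$, and list them as $i_1,i_2,\dots$ by increasing label. Let $I_k=\{i_1,\dots,i_k\}$, and let $I$ be the set of rows with label at most $\tau$. Replacing the rows of $X^\circ$ in $I$ by independent heavy rows turns $M^\circ$ into a copy $M$ of $M_s$, with $M^I=(M^\circ)^I$. Since $\tau n\ge1/\eps$, Chebyshev's inequality gives
\begin{equation}\label{size}
\P(\tau n/2\le|I|\le2\tau n)\ge1-4\eps .
\end{equation}
By Lemma \ref{lem:apriori} and H\"older's inequality,
\begin{equation}\label{s0}
\frac1n\E\big[f_T(M)-f_T(M^I)\big]\le C\tau^b .
\end{equation}

{\it Step 1: after the deletion, few singular values are small.} Let $m=\lceil\tau n/2\rceil$ and $\cD=\{|I|\ge m,\ D_T(M^I)\ge10\eps n/T\}$. Fix $k<m$, and write $N_k=(M^\circ)^{I_k}$, $P=P_{T'}(N_k)$ and $\eta=e^{-T'}$. Given $M^\circ$ and $I_k$, the index $i_{k+1}$ is uniform outside $I_k$. So by \eqref{row},
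$$\E\big[f_{T'}(N_{k+1})-f_{T'}(N_k)\big]=\E\,\frac1{n-k}\sum_{i\notin I_k}\frac12\log\frac{P_{ii}}{\eta^2}.$$
Each term with $P_{ii}\ge e^{-T/2}$ is at least $T/2$. Let $S$ index the other terms. By Hadamard's inequality and interlacing, their sum is at least
$$\tfrac12\log\det\big((N_kN_k^*+\eta^2)^{-1}\big)_{SS}\ge-\sum_l\log(1+s_l(M^\circ)).$$
On $\cD$ we have $I_k\subset I$, and hence $D_T(N_k)\ge10\eps n/T$. By Corollary \ref{cor:spread}, the expected increment is at least $\frac12\theta T(\P(\cD)-C\eps)-C$. The $m$ expected increments sum to at most $Cn$, by \eqref{interlace}. Thus $\P(\cD)\le C\eps+C/(\theta\Lambda)\le C\eps$. Now \eqref{count} and \eqref{size} give
\begin{equation}\label{s1}
\frac1n\E\big[f_T(M^I)-f_{T'}(M^I)\big]\le C\eps^b .
\end{equation}

{\it Step 2: restoring the heavy rows.} Put $t=\delta T$. Fix $k>\delta\tau n$, work on the event $\{k\le|I|\}$, and let $Q=Q_{T'}(M^{I_k})$. Call a row $r$ of $M$ with index in $I_k$ {\it weak} if $rQr^*\le e^{-4t}$. Call $Q$ {\it spread} if $Q_{jj}\ge e^{-t}$ for at least $\delta^{3a}n$ indices $j$. We claim that
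\begin{equation}\label{weak}
\P(k\le|I|,\ \text{row }i_k\text{ is weak})\le C\delta .
\end{equation}

Suppose first that $Q$ is spread. Condition on $B$, $z$, the labels and the rows outside $I_k$. The $L$ marks of row $i_k$ are then in uniformly random off-diagonal positions. By Chebyshev's inequality, outside an event of probability $C\delta^2$, at least $\delta^{-2}/4$ of them are in positions $j$ with $Q_{jj}\ge e^{-t}$. Condition further on everything except the fair coins that choose the entries at these positions. Changing one coin changes the vector $rQ^{1/2}$ by a fixed vector of norm at least $he^{-t/2}$. This exceeds $2e^{-2t}$, because $t\ge1+\log(1/h)$. By Kleitman's theorem (Proposition \ref{prop:kleitman}), $\|rQ^{1/2}\|\le e^{-2t}$ has conditional probability at most $2\delta$.

Suppose next that at least $\delta k$ rows in $I_k$ are weak. Let $G$ be the $k\times n$ matrix of the rows of $M$ in $I_k$. By a trace bound on the weak rows and interlacing, $GQG^*$ has at least $\delta k/2$ eigenvalues that are at most $2e^{-4t}$. Let $V_0$ be a $k$-dimensional subspace of $\ker M^{I_k}$. Since $Q$ dominates the orthogonal projection onto $V_0$, the map $G:V_0\to\C^k$ has at least $\delta k/2$ singular values that are at most $e^{-t}$. So there is a subspace $V\subset\ker M^{I_k}$ on which $\|Mv\|\le e^{-t}\|v\|$, with
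$$\dim V\ge\delta k/2\ge\delta^3\Lambda n/(2t)\ge\delta^3n/t .$$
Apply Lemma \ref{lem:spread} with $\delta^3$ in place of $\eps$, with $N=M^{I_k}$ and $\eta=e^{-T'}$. It shows that, with probability at least $1-C\delta^3$, either $Q$ is spread or fewer than $\delta k$ rows are weak. Given $M$, $I$ and the set $I_k$, the index $i_k$ is uniform in $I_k$. In the second case it is therefore weak with conditional probability at most $\delta$. This proves \eqref{weak}.

By \eqref{row}, $f_{T'}(M^{I_k})-f_{T'}(M^{I_{k-1}})$ is always at most $T'$, and it is at most $2t$ unless row $i_k$ is weak. Sum over $k\le|I|$ on the event $\{|I|\le2\tau n\}$, and use \eqref{interlace} and \eqref{size} on its complement. We obtain
\begin{equation}\label{s2}
\frac1n\E\big[f_{T'}(M^I)-f_{T'}(M)\big]\le\delta\tau T'+2\tau(2t+C\delta T')+C\eps^b\le C\eps^b,
\end{equation}
since $\tau\delta T=\eps$. Adding \eqref{s0}, \eqref{s1} and \eqref{s2} gives $\Phi_T(s)-\Phi_{T'}(s)\le C\tau^b+C\eps^b$. Choose $\eps$ small and then $T_*$ large.
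\end{proof}

\section{Passing through many scales}\label{sec:many}

There are of order $\log n$ scales between a constant and $n$, so the errors in Proposition \ref{prop:one} cannot simply be added. We obtain summable errors by moving slightly along the path $X_s$ at each scale. While many singular values are small, the regularized determinant grows quickly with $s$. As it is bounded, this cannot go on for long.

\begin{lem}[One step back in time]\label{lem:step}
Put $a'=2a+2$, and let $\eps$ be small enough. Suppose that $\eps^{-a'}\le T\le\eps^{a'}n$, that $T\ge10\log(2/h)$, and that $\eps^{-a'}/T\le s\le1$. Then there is $s'\in[s-\eps^{-a'}/T,\,s]$ such that
$$\Phi_{T'}(s)\ge\Phi_T(s')-C\eps^b .$$
\end{lem}

\begin{proof}
Let $\theta=\eps^a$ and $m=\lceil1/(\eps\theta^2)\rceil$, so that $m\le2\eps n/T$. Let $I_k$ consist of the first $k$ rows in an independent uniformly random order. For $y\in[0,1]$ define
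$$\Psi(y):=\frac1{mn}\sum_{k=0}^{m-1}\E f_{T'}(M_y^{I_k}),\qquad\cE_y:=\{D_T(M_y)\ge20\eps n/T\}.$$
By Lemma \ref{lem:apriori}, $|\Psi|\le C$ and $|\Psi-\Phi_{T'}|\le C\eps^b$. Both $\Psi(y)$ and $\P(\cE_y)$ are polynomials in $e^{-\kappa y/n}$. Since each entry is overwritten at rate $\kappa/n$,
\begin{equation}\label{deriv}
\Psi'(y)=\frac{\kappa}{mn^2}\sum_{k=0}^{m-1}\E\sum_{i\notin I_k}\sum_{j\ne i}\Big[f_{T'}\big(M_y^{I_k}+d_{ij}e_ie_j^\top\big)-f_{T'}\big(M_y^{I_k}\big)\Big].
\end{equation}
Here $d_{ij}$ is a fresh sample from $\omega$ minus the current entry $X_y(i,j)$. Whatever the current entry, $|d_{ij}|\ge h/2$ with probability at least $1/2$. We bound each bracket by \eqref{entry} and treat its two terms in turn.

On $\cE_y$ we have $D_T(M_y^{I_k})\ge10\eps n/T$. By Corollary \ref{cor:spread}, outside an event of probability $C\eps$ there are then at least $\theta^2n^2/2$ pairs $i\ne j$ with $P_{ii}Q_{jj}\ge e^{-T}$. For such a pair, if $|d_{ij}|\ge h/2$, then
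$$|d_{ij}|^2P_{ii}Q_{jj}\,e^{2T'}\ge(h/2)^2e^{1.2T}\ge e^T .$$
So the first terms of \eqref{entry} contribute at least $\kappa\theta^2T(\P(\cE_y)-C\eps)/8$ to \eqref{deriv}.

The second terms telescope. Write $Q^{(k)}=Q_{T'}(M_y^{I_k})$. The set $I_{k+1}$ is $I_k$ together with a uniformly chosen $i\notin I_k$, and $Q^{(k)}\le Q^{(k+1)}\le1$. So the total amount subtracted in \eqref{deriv} is at most
$$\frac\kappa{2mn}\sum_{k=0}^{m-1}\E\sum_{j=1}^n\log\frac{Q^{(k+1)}_{jj}}{Q^{(k)}_{jj}}\le-\frac\kappa{2mn}\E\log\det Q^{(0)}=\frac\kappa m\big(T'+\Phi_{T'}(y)\big)\le\frac{CT}m,$$
where we used Hadamard's inequality. As $1/m\le\eps\theta^2$, there is a constant $C_1$ with
$$\Psi'(y)\ge\frac{\kappa\theta^2T}8\big(\P(\cE_y)-C_1\eps\big).$$

If $\P(\cE_y)>2C_1\eps$ throughout $[s-\eps^{-a'}/T,s]$, then $\Psi$ increases by at least $c/\eps$ on this interval. For small $\eps$ this contradicts $|\Psi|\le C$. So there is a largest $s'$ in the interval with $\P(\cE_{s'})\le2C_1\eps$, and $\Psi(s)\ge\Psi(s')$. Hence $\Phi_{T'}(s)\ge\Phi_{T'}(s')-C\eps^b$. Finally, \eqref{count} with $I=\emptyset$ and $x=20\eps$ gives $\Phi_{T'}(s')\ge\Phi_T(s')-C\eps^b$.
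\end{proof}

\begin{prop}[No loss over many scales]\label{prop:many}
For every $\gamma>0$ there is $K\ge1$ with the following property. Let $T\ge\max(K,10\log(2/h))$ and $\hat T=1.1^\ell T\le n/K$, where $\ell\ge0$ is an integer. Then for some $s\in[1-K/T,1]$,
$$\Phi_{\hat T}(1)\ge\Phi_T(s)-\gamma .$$
\end{prop}

\begin{proof}
For small $\eps$ put $K=22\eps^{-a'}$, and for $0\le j<\ell$ put
$$T_j=1.1^jT,\qquad\eps_j=\eps\cdot1.1^{-\min(j,\ell-j)/(2a')}.$$
Then $\eps_j^{-a'}\le T_j\le\eps_j^{a'}n$, and
$$\sum_j\eps_j^{-a'}/T_j\le\frac{\eps^{-a'}}T\sum_{j\ge0}1.1^{-j/2}\le\frac KT\le1,\qquad\sum_j\eps_j^b\le C\eps^b .$$
Starting from $s=1$, apply Lemma \ref{lem:step} with $(T_j,\eps_j)$ for $j=\ell-1,\dots,0$. The total error is $C\eps^b$, which is at most $\gamma$ for small $\eps$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

Three more lemmas are needed. The first lets us return to time $1$.

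\begin{lem}[Continuity in time]\label{lem:lip}
For $s\in[0,1]$, $\ |\Phi_T(s)-\Phi_T(1)|\le(1-s)T+C(1-s)^b$.
\end{lem}

\begin{proof}
Let $I$ be the set of rows in which some entry is overwritten during $[s,1]$. Then $M_s^I=M_1^I$ and $\E|I|\le(1-s)n$. Apply \eqref{interlace} to both matrices, and then H\"older's inequality.
\end{proof}

When $h\to0$, the two preceding sections say nothing about $T\ll\log(1/h)$. The second lemma covers this range, using the many small entries in each row.

\begin{lem}[Small entries]\label{lem:small}
If $h<1$ and $0\le T_0\le T_1$, then $\Phi_{T_0}(s)-\Phi_{T_1}(s)\le C(e^{-T_0}+hT_1)$ for all $s$.
\end{lem}

\begin{proof}
Let $\eta=e^{-T}$ and $P=P_T(M_s)$. Since $\partial_Tf_T(M_s)=-\tr P$, it suffices to show that $\E\tr P\le Cn(\eta+h)$.

Fix a row $r$ of $M_s$, with index $i$, and condition on $B$, $z$ and the other rows. Put $Q'=Q_T(M_s^{\{i\}})$ and $y=\frac1n\sum_{j\ne i}Q'_{jj}$. Generate each entry of row $i$ of $X_s$ by drawing two independent samples from $\cL_s$ and choosing one by a fair sign $\epsilon_j$. Let $d_j$ be half their difference if that has modulus at most $h$, and $d_j=0$ otherwise. Then $r=w+\sum_{j\ne i}\epsilon_jd_je_j^\top$, where $w$ does not depend on the signs with $d_j\ne0$. By \eqref{var} and \eqref{laws}, $\E|d_j|^2\ge c/n$.

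The variable $S=\sum_{j\ne i}|d_j|^2Q'_{jj}$ has mean at least $cy$, and variance at most $h^2$ times its mean. Given $w$ and the $d_j$, the variable $rQ'r^*$ has mean $wQ'w^*+S$. Because $0\le Q'\le1$, its variance is at most
$$4h^2\|Q'w^*\|^2+2\sum_{j,k}|d_j|^2|d_k|^2|Q'_{jk}|^2\le4h^2(wQ'w^*+S).$$
By Chebyshev's inequality, applied twice, $rQ'r^*\ge cy/4$ outside an event of conditional probability $Ch^2/y$. Thus $P_{ii}=\eta^2/(\eta^2+rQ'r^*)$ has conditional mean at most $C(\eta^2+h^2)/y$.

Let $x=\eta+h\ge1/n$. We have $\tr Q'\ge\tr Q_T(M_s)=\tr P$. So on $\{\tr P\ge2xn\}$ we have $y\ge x$ for every $i$. Therefore $\frac1n\E\tr P\le2x+C(\eta^2+h^2)/x\le Cx$.
\end{proof}

The third lemma is the Hermitian input, in which $z$ is fixed. It follows the moment method of \cite{Zak,Jun}.

\begin{lem}[Shifted singular values]\label{lem:sv}
Let $(\cC_n)$ and $(\cA_n)$ be independent Hermitian and non-Hermitian \LK\ ensembles. For each $z\in\C$, $\nu_{\cC_n+\cA_n-z}$ converges weakly in probability to a nonrandom probability measure $\nu_z$, which depends only on $z$ and the characteristics.
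\end{lem}

\begin{proof}
Let $K$ be an atom of neither L\'evy measure. In both ensembles, replace $\xi_n$ by $\zeta_n=\xi_n1_{\{|\xi_n|\le K\}}-\E[\xi_n1_{\{|\xi_n|\le K\}}]$, and let $M$ be the resulting shifted sum. In this proof $C$ may depend on $K$, $z$ and the ensembles. By Proposition \ref{prop:ID}, $n\E|\zeta_n|^q\le C^q$ for $q\ge2$, and for integers $q\ge1$,
$$n\E|\zeta_n|^{2q}\to\sigma^21_{\{q=1\}}+\int_0^Kx^{2q}\,\Pi(dx).$$

Expand $\frac1n\E\tr(MM^*)^p$ over closed walks of length $2p$. Each step either stays put, with a factor $-z$ or $-\bar z$, or uses one of the independent entries or its conjugate. Group the walks into at most $(Cp)^{2p}$ patterns, according to the type of each step and to which vertices coincide. A pattern contributes only if each entry that it uses is used at least twice. If it has $v$ vertices and uses $e$ independent entries, then $e\ge v-1$ and its contribution is at most $C^{2p}n^{v-1-e}$.

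So only patterns with $e=v-1$ survive. These are walks on a tree with one entry per edge. Such a walk crosses each edge equally often in the two directions, so each entry occurs as often as its conjugate. Hence the moments converge, and their limits depend only on $z$, $K$ and the characteristics. The limit of order $2p$ is at most $(Cp)^{2p}$. By Carleman's criterion, applied to the symmetrized measures, $\E\nu_M$ converges weakly to some $\nu_z^K$.

Resampling the entries $(i,j)$ and $(j,i)$ with $j<i$, for one $i$, changes $M$ by a matrix of rank at most $2$. It thus changes the distribution function of $\nu_M$ by at most $2/n$. By the bounded differences inequality, $\nu_M\to\nu_z^K$ in probability.

The centering matrices have bounded Hilbert--Schmidt norm, so they do not affect the limit. The expected rank of the discarded part is at most $n(\Pi_\cC+\Pi_\cA)((K,\infty))+o(n)$. Hence $\nu_z^K$ is Cauchy in the L\'evy metric as $K\to\infty$, and $\nu_{\cC_n+\cA_n-z}$ converges in probability to its limit.
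\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:def}]
Fix $\gamma\in(0,1)$. Since $\Phi_T$ is monotone in $T$, \eqref{UI} will follow if every subsequence has a further subsequence, and a constant $T_0$, along which eventually
\begin{equation}\label{goal}
\Phi_{T_0}(1)-\Phi_\infty(1)\le C\gamma .
\end{equation}
We may therefore assume that either $\inf_nh_n>0$ or $h_n\to0$.

Let $K$ be given by Proposition \ref{prop:many}. Below we choose $T_1$ with $\max(K,10\log(2/h))\le T_1\le n/K$. Let $\hat T$ be the largest number of the form $1.1^\ell T_1$ that is at most $n/K$. By \eqref{tail}, there is $K'$ such that $\Phi_T(1)-\Phi_\infty(1)\le\gamma$ for $T\ge K'n$ and $n$ large. The number of scales between $\hat T$ and $K'n$ is bounded in terms of $K$ and $K'$. As $\log(1/h)\le C\log n$, Proposition \ref{prop:one} applies to each of them, and so $\Phi_\infty(1)\ge\Phi_{\hat T}(1)-2\gamma$ for large $n$. By Proposition \ref{prop:many}, there is then $s\in[1-K/T_1,1]$ with
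\begin{equation}\label{mid}
\Phi_\infty(1)\ge\Phi_{T_1}(s)-3\gamma .
\end{equation}

Suppose that $\inf_nh_n>0$. Choose $\ell_0$ with $1.1^{\ell_0}\ge K/\gamma$, let $T_0$ be a large constant, and put $T_1=1.1^{\ell_0}T_0$. Applying Proposition \ref{prop:one} $\ell_0$ times, with error $\gamma/\ell_0$, gives $\Phi_{T_1}(s)\ge\Phi_{T_0}(s)-\gamma$. Since $(1-s)T_0\le\gamma$ and $T_0$ is large, Lemma \ref{lem:lip} gives $\Phi_{T_0}(s)\ge\Phi_{T_0}(1)-2\gamma$. With \eqref{mid}, this proves \eqref{goal}.

Suppose that $h_n\to0$. Put $T_0=\log(1/\gamma)$ and $T_1=h^{-1/2}\le Cn^{1/4}$. Lemma \ref{lem:small} gives $\Phi_{T_1}(s)\ge\Phi_{T_0}(s)-C\gamma-o(1)$. Since $s\to1$, Lemma \ref{lem:lip} gives $\Phi_{T_0}(s)=\Phi_{T_0}(1)+o(1)$. Again \eqref{goal} follows, and \eqref{UI} is proved.

The last assertion is Girko's Hermitization. For finite $T$, the convergence of $\nu_{Y_n-z}$ and the bound $\E H(Y_n)\le C$ imply that
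$$\frac1nf_T(Y_n-z)\to U_T(z):=\frac12\int\log(x^2+e^{-2T})\,\nu_z(dx)$$
in $L^1(\P)$, where $\P$ again includes the average over $z$. The functions $U_T$ are bounded in $L^1$ by \eqref{interlace}, and they decrease to $U$. So $U_T\to U$ in $L^1$. By \eqref{UI}, $\frac1n\log|\det(Y_n-z)|\to U(z)$ in $L^1(\P)$, for every $R$.

Let $\mu_n$ be the ESD of $Y_n$. For smooth compactly supported $\varphi$ it follows that, in probability,
$$\int\varphi\,d\mu_n=\frac1{2\pi n}\int\Delta\varphi(z)\log|\det(Y_n-z)|\,dz\ \longrightarrow\ \frac1{2\pi}\int\Delta\varphi(z)\,U(z)\,dz .$$
By Weyl's inequality \eqref{weyl}, $\E\int\log(1+|\lambda|)\,\mu_n(d\lambda)\le\E H(Y_n)\le C$. Hence no mass escapes to infinity, $\Delta U/2\pi$ is a probability measure, and the convergence is weak.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $B_n=\cC_n$ and $X_n=\cA_n$. Proposition \ref{prop:ID} and \eqref{LM} give the bound on the entries in \eqref{H1}, for both ensembles. The row-by-row estimate in the proof of Lemma \ref{lem:apriori} does not use independence between rows, so $\E H(\cC_n)\le C$.

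If \eqref{H2} failed, the sum of $n$ independent copies of $\xi_n-\xi_n'$ would tend to $0$ in probability along a subsequence. The limit law of the row sums would then be a point mass. So \eqref{H2} holds when $(\cA_n)$ is nondegenerate, and the result follows from Theorem \ref{thm:def} and Lemma \ref{lem:sv}.

If $\cA_n=0$, then every singular value of $\cC_n-z$ is at least $|\Im z|$. So \eqref{UI} is immediate, and the Hermitization argument applies unchanged.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:iid}]
For a nondegenerate ensemble, take $\cC_n=0$ in Theorem \ref{thm:main}. For a degenerate one, Lemma \ref{lem:sv} and comparison with the zero ensemble give $\nu_{\cA_n}\to\delta_0$. Since $\E H(\cA_n)\le C$, we get $\frac1n\E\sum_k\log(1+s_k(\cA_n))\to0$. By \eqref{weyl}, the ESD tends to $\delta_0$.

Finally let $\Pi=0$ and $\sigma>0$, and let $G_n$ have i.i.d.\ circular complex Gaussian entries of variance $\sigma^2/n$. Its off-diagonal part has characteristics $(\sigma^2,0)$. Its diagonal has Hilbert--Schmidt norm bounded in $L^2$, so it does not affect $\nu_z$. By Theorem \ref{thm:def}, with $B_n$ this diagonal, $G_n$ has the same LSD as $\cA_n$. That LSD is the uniform law on the disc of radius $\sigma$, by the circular law for Gaussian matrices (see \cite{BC}).
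\end{proof}

\appendix
\section{Some additional tools}

\paragraph{Infinite divisibility.} We use one direction of the classical criterion for triangular arrays; see \cite[Corollary 15.16]{Kal}.

\begin{prop}\label{prop:ID}
Let $\xi_n$ be the entry of a \LK\ ensemble with characteristics $(\sigma^2,\Pi)$, and let $K>0$ satisfy $\Pi(\{K\})=0$. Then $n\P(|\xi_n|\in\cdot)\to\Pi$ weakly on $(K,\infty)$, the sequence $n\E[\xi_n1_{\{|\xi_n|\le K\}}]$ converges, and
$$n\E\big[|\xi_n|^21_{\{|\xi_n|\le K\}}\big]\to\sigma^2+\int_0^Kx^2\,\Pi(dx)<\infty .$$
\end{prop}

\paragraph{Anti-concentration.} The following is Kleitman's form of the Littlewood--Offord inequality \cite{Kle}.

\begin{prop}\label{prop:kleitman}
Let $x_1,\dots,x_l$ be vectors of norm at least $\rho$ in a Hilbert space. A set of diameter less than $\rho$ contains at most $\binom l{\lfloor l/2\rfloor}\le2^l/\sqrt l$ of their $2^l$ subset sums, counted with multiplicity.
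\end{prop}

\paragraph{Subharmonic functions.} We use two standard facts; see \cite{Ran}. The logarithm of a sum of squared moduli of polynomials of degree at most $n$, not all zero, is subharmonic, and its Riesz measure $\Delta F/2\pi$ has mass at most $2n$. If $F$ is subharmonic on $\C$ with Riesz mass $m$, then
\begin{equation}\label{jensen}
\int_\C\Big(\frac1{\pi r^2}\int_{|w-z|\le r}F(w)\,dw-F(z)\Big)dz=\frac{\pi r^2}4\,m .
\end{equation}
By the Riesz decomposition, \eqref{jensen} reduces to the case $F(z)=\log|z|$, where it is a direct computation.

\paragraph{Eigenvalues and singular values.} The matrix inequalities named in the text can be found in \cite{HJ}. In particular, Weyl's inequality implies that the eigenvalues $\lambda_k$ of a square matrix $Y$ satisfy
\begin{equation}\label{weyl}
\sum_k\log(1+|\lambda_k|)\le\sum_k\log(1+s_k(Y)).
\end{equation}

\end{document}
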